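\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Gbar}{\overline{G_0(R)}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
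\numberwithin{equation}{section}

\begin{document}

\title[Cohen-Macaulay cones and Cohen-Macaulay ideals]
{Bounds for the Cohen-Macaulay cone and finiteness of Cohen-Macaulay ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a Noetherian local ring. We show that the theorem of Dao and
Kurano on the boundary of the Cohen-Macaulay cone holds with no hypothesis
on $R$. For excellent normal $R$ we bound the first Chern class of a maximal
Cohen-Macaulay module, in a local N\'eron-Severi lattice, linearly in the
rank. We prove that such a ring has only finitely many maximal Cohen-Macaulay
modules of rank one if the class group of its strict henselization is
finitely generated, or if it satisfies $(R_2)$ and $(S_3)$. Together with
three examples, this settles the three finiteness conjectures of Dao and
Kurano. We also show that an $F$-finite strongly $F$-regular local ring has
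a finitely generated class group.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a Noetherian local ring, and let $\Gbar$ be Kurano's Grothendieck
group modulo numerical equivalence \cite{Ku}. The classes of maximal
Cohen-Macaulay (MCM) modules span the Cohen-Macaulay cone
\[
C_{CM}(R)=\sum_{M:\,\mathrm{MCM}}\RR_{\ge0}[M]\subset\Gbar_\RR
\]
of Chan and Kurano \cite{CK}. Suppose that $R$ is Cohen-Macaulay, is a domain,
and has a regular alteration. Dao and Kurano \cite[Theorems 3.1 and 3.3]{DK}
proved that the closure of this cone then has no nonzero point of rank zero,
so that the MCM modules of a given rank have finitely many numerical classes.
Our first result, Theorem~\ref{cone}, removes all three hypotheses.

The main application in \cite{DK} is to a question attributed to Hochster:
when does a normal local domain have only finitely many MCM modules of rank
one? Numerical equivalence is too coarse to answer this, because it can kill
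divisor classes of infinite order even when $\Cl(R)$ is finitely generated
\cite[Section 5]{DK}. We therefore use a quotient $N^1(R)$ of $\Cl(R)$ in
which, up to torsion, only the classes that become divisible over the strict
henselization $R^{sh}$ are killed. Our main technical result,
Theorem~\ref{main}, says that for every excellent normal local domain $N^1(R)$
is a lattice, and that
\[
\|c_1(M)\|\le C\cdot\rank M\qquad\text{for every MCM module }M .
\]

Dao and Kurano conjectured that a normal local domain $R$ has only finitely
many MCM modules of rank one in each of three situations
\cite[Conjectures 4.3--4.5]{DK}. We obtain the following answers. The positive
ones hold in every characteristic, including mixed characteristic.
\begin{enumerate}
\item \emph{$R$ is defined over an algebraically closed field and $\Cl(R)$ is
finitely generated.} The conjecture fails for a local ring of a complex quartic
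surface (Example~\ref{ex1}). It holds if $R$ is excellent and henselian with
algebraically closed residue field (Theorem~\ref{conj}).
\item \emph{$\Cl(R^{sh})$ is finitely generated.} The conjecture holds for all
excellent $R$ (Theorem~\ref{conj}). Excellence cannot be dropped
(Example~\ref{ex2}).
\item \emph{$R$ is an excellent isolated singularity of dimension at least
three.} The conjecture holds if $R$ is Cohen-Macaulay. In fact the conclusion
holds for every excellent local ring satisfying $(R_2)$ and $(S_3)$
(Theorem~\ref{R2S3}). It fails in depth two (Example~\ref{ex3}).
\end{enumerate}
The positive results also apply to first Chern classes in every rank. As a
further application, Theorem~\ref{Freg} shows that $F$-finite strongly
$F$-regular local rings have finitely generated class groups, which answers a
question of Polstra \cite{Po}.

Finiteness in rank one was known for normal semigroup rings (Bruns and
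Gubeladze \cite{BG}), for graded rings of depth at least three with smooth
$\operatorname{Proj}$ over an algebraically closed field of characteristic zero
(Karroum, see \cite[Example 4.9]{DK}), and for three-dimensional isolated
hypersurface singularities having a suitable resolution \cite{DK}. Takahashi
\cite{Ta} related the problem to the cone of MCM modules in
$(\ZZ\oplus\Cl(R))_\RR$, and proved finiteness on certain cyclic subgroups of
$\Cl(R)$. In place of resolution of singularities, our proofs use Gabber's
theorems on excellent schemes \cite{ILO}.

\section{Notations and preliminary results}

Local rings are Noetherian, and modules are finitely generated. The letter $C$
denotes a constant. It may depend on the ring and on auxiliary choices, but not
on the module, divisor or function being estimated.

Let $(R,\m,k)$ be a local ring of dimension $d$. A bounded complex $\FF$ of
finite free modules with homology of finite length gives a homomorphism
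\[
\chi_\FF:G_0(R)\to\ZZ,\qquad
\chi_\FF(M)=\sum_i(-1)^i\operatorname{length}H_i(\FF\otimes M).
\]
The group $\Gbar$ is the quotient of $G_0(R)$ by the common kernel of these maps.

Suppose that $R$ is a normal domain with fraction field $K$. We write $\Div(R)$
for the group of Weil divisors. For $D\in\Div(R)$ put
\[
\OO(D)=\{s\in K^\times\mid \dv s+D\ge0\}\cup\{0\},\qquad
\tr(D)=\OO(D)\OO(-D)\subset R .
\]
If $M$ has rank $r$, then $c_1(M)\in\Cl(R)$ is the class of any $D$ with
$(\bigwedge^rM)^{**}\simeq\OO(D)$. An MCM module of rank one is reflexive, so it
is determined by its first Chern class.

We shall use the following standard facts. A flat local homomorphism of normal
domains is injective on class groups. A regular homomorphism $R\to T$ preserves
the conditions $(R_i)$ and $(S_i)$, and the regular locus of $T$ is the inverse
image $U_T$ of the regular locus $U$ of $R$. In particular $\Cl(T)=\Pic(U_T)$ if
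$T$ is local. By Popescu's theorem \cite{Pop}, $T$ is a filtered colimit of
smooth $R$-algebras.

For any local ring $R$, let $\check R$ denote the completion of $R^{sh}$. Base
change to $\check R$ preserves lengths and MCM modules. If $R$ is excellent, then
so is $R^{sh}$, and the maps $R\to R^{sh}\to\check R$ are regular.

\begin{Theorem}[Gabber]\label{gabber}
Let $R$ be a complete local ring and $X=\Spec R$.
\begin{enumerate}
\item If $R$ is a domain, it is finite over a complete regular local subring with
the same residue field, in such a way that the extension of fraction fields is
separable.
\item If $R$ is a domain, there are a normal integral scheme $Y$, a projective,
surjective, generically finite morphism $\pi:Y\to X$, and a finite open cover
$Y=\bigcup V_j$ with the following property. Each $V_j\to X$ factors through a
regular integral scheme $X_j$ that is of finite type, dominant and generically
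finite over $X$.
\item Suppose that $k$ is separably closed and that the prime $\ell$ is invertible
in $k$. Then the residue fields of $X$ have $\ell$-cohomological dimension at most
$d$. For every open $W\subset X$, the \'etale cohomology groups $H^i(W,\ZZ/\ell)$
are finite, and vanish for large $i$.
\end{enumerate}
\end{Theorem}

In \cite{ILO}, see Expos\'e IV for (1), and Expos\'es XV and XIII for (3).
Statement (2) is weak local uniformization (Expos\'e VII, Th\'eor\`eme 1.1),
combined with the standard form of covers in the alteration topology (Expos\'e II,
Section 3), Chow's lemma and normalization. Note that $Y$ need not be regular and
that $X_j\to X$ need not be proper.

For a regular local ring $A$, we denote the $\m_A$-adic order valuation by $\ord$.

\begin{Lemma}\label{izumi}
Let $A$ be a complete regular local ring. Let $Y$ be a normal integral scheme that
is of finite type, dominant and generically finite over $A$, and let $E$ be a prime
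divisor on $Y$. Then $\ord_E f\le C\ord f$ for all $0\ne f\in A$.
\end{Lemma}

\begin{proof}
Let $P\in\Spec A$ be the image of the generic point of $E$. By the dimension
formula, $\ord_E$ restricts to a divisorial valuation centered at the maximal ideal
of $A_P$. By the theorem of Izumi and Rees \cite{Re,HS}, any two divisorial
valuations centered at the maximal ideal of an excellent, analytically irreducible
local domain are bounded on that ring by constant multiples of each other. Hence
$\ord_Ef\le C\ord_{PA_P}f$. Finally, $\ord_{PA_P}f\le\ord f$ by the theorem of
Zariski and Nagata \cite[(38.3)]{Na}.
\end{proof}

Let $R$ be an excellent normal local domain. Let $\Cl^\tau(R)$ be the group of
classes having a positive multiple that is divisible in $\Cl(R^{sh})$ by every
integer invertible in $R$. We define
\[
N^1(R)=\Cl(R)/\Cl^\tau(R).
\]
This group is torsion-free.

\begin{Lemma}\label{descent}
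The map $\Cl(R)\to\Cl(\check R)$ induces an injection $N^1(R)\to N^1(\check R)$.
\end{Lemma}

\begin{proof}
We may assume $R=R^{sh}$. Let $U$ be the regular locus. It suffices to show that
if $L\in\Pic(U)$ becomes an $n$-th power on $U_{\check R}$, then it is an $n$-th
power. By Popescu's theorem, $L$ is an $n$-th power on $U_P$ for some smooth
$R$-algebra $P$ mapping to $\check R$. Since $R$ is henselian, $P\to\check R\to k$
lifts to an $R$-algebra map $P\to R$. Now pull back along this map.
\end{proof}

\section{On the Cohen-Macaulay cone of an arbitrary local ring}

Kurano \cite[Theorem 3.1 and Remark 3.5]{Ku} proved the next statement for rings
admitting regular alterations.

\begin{Proposition}\label{lattice}
For every local ring $R$, the group $\Gbar$ is free of finite rank.
\end{Proposition}

\begin{proof}
It suffices to bound the ranks of all finite matrices $(\chi_{\FF_i}(M_j))$.
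Indeed, finitely many of the $\chi_\FF$ then span all the others over $\QQ$, and
these embed $\Gbar$ in some $\ZZ^s$. The matrices are unchanged by base change to
$\check R$, so we may assume that $R$ is complete and $k$ is separably closed.

Fix an odd prime $\ell$ invertible in $k$, and let $\mathcal K=L_{K(1)}K$ be
$K(1)$-localized algebraic $K$-theory at $\ell$. Its values are $\ell$-complete
spectra. We use Thomason's descent theorem \cite{Th}, \cite[Section 11]{TT}, in the
generality given by \cite{CM}. Let $Z$ be a finite-dimensional Noetherian
$\ZZ[1/\ell]$-scheme whose residue fields have uniformly bounded
$\ell$-cohomological dimension. Then there is a spectral sequence
\[
H^i_{\text{\'et}}(Z,\mu_\ell^{\otimes j})\Longrightarrow
\pi_{2j-i}(\mathcal K(Z)/\ell).
\]
Also $\pi_0\mathcal K(k)=\ZZ_\ell$, and $K_0(k)\to\pi_0\mathcal K(k)$ is the
inclusion $\ZZ\subset\ZZ_\ell$.

Put $X=\Spec R$ and $W=X\setminus\{\m\}$. By Theorem~\ref{gabber}(3), the spectra
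$\mathcal K(X)/\ell$ and $\mathcal K(W)/\ell$ have finite homotopy groups. By the
localization sequence \cite[Theorem 7.4]{TT}, so does
$\mathcal K(X\text{ on }\m)/\ell$. By $\ell$-completeness,
$\Lambda=\pi_0\mathcal K(X\text{ on }\m)$ is a finitely generated $\ZZ_\ell$-module.

For a module $M$, the functor $\FF\mapsto\FF\otimes M$ takes perfect complexes
supported at $\m$ to bounded complexes with homology of finite length. By
d\'evissage, the $K$-theory of the latter is $K(k)$. We obtain a $\ZZ_\ell$-linear
map $\Lambda\to\ZZ_\ell$ sending the class of $\FF$ to $\chi_\FF(M)$. Hence each of
our matrices has rank at most $\rank_{\ZZ_\ell}\Lambda$.
\end{proof}

Fix a system of parameters $y_1,\dots,y_d$, and let $e:\Gbar_\RR\to\RR$ be the
Euler characteristic given by its Koszul complex. Thus $e(M)$ is the multiplicity
of $M$, which is zero if $\dim M<d$. For a domain, $e(M)=e(R)\rank M$.

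\begin{Theorem}\label{cone}
Let $R$ be any local ring, and fix a norm on $\Gbar_\RR$. There is a constant $C$
such that
\[
\|\alpha\|\le C\,e(\alpha)\qquad\text{for all $\alpha$ in the closure of }C_{CM}(R).
\]
In particular, this closure meets the span of the modules of dimension less than
$d$ only at the origin, and the MCM modules of bounded multiplicity have finitely
many classes in $\Gbar$.
\end{Theorem}

\begin{proof}
By Proposition~\ref{lattice}, it suffices to prove $|\chi_\FF(M)|\le C\,e(M)$ for
one fixed $\FF$ and all MCM modules $M$. The module of homotopy classes of
endomorphisms of $\FF$ has finite length. So for some $t$, every $y_j^t$ is
null-homotopic on $\FF$. Let $\mathbb K$ be the Koszul complex on
$y_1^t,\dots,y_d^t$. The cone of a null-homotopic map splits, so $\FF$ is a direct
summand of $\FF\otimes\mathbb K$.

Since $M$ is MCM, $\mathbb K\otimes M$ resolves $\overline M=M/(y_1^t,\dots,y_d^t)M$,
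which has length $t^de(M)$. Therefore
\[
\operatorname{length}H_i(\FF\otimes M)\le
\operatorname{length}H_i(\FF\otimes\overline M)\le(\rank\FF_i)\,t^d\,e(M).
\]
Summing over $i$ completes the proof.
\end{proof}

\section{On the first Chern classes of Cohen-Macaulay modules}\label{chern}

Until Theorem~\ref{main}, let $R$ be a complete normal local domain of dimension
$d\ge2$ with separably closed residue field. Fix a regular subring $A\subset R$ as
in Theorem~\ref{gabber}(1), and fix $\pi:Y\to X$, $V_j$ and $X_j$ as in
Theorem~\ref{gabber}(2). Let $K_A\subset K$ be the fraction fields of $A\subset R$,
and let $\Nm:K\to K_A$ be the norm. Every nonzero $g\in R$ divides $\Nm g\in A$. So
we can define the \emph{size} of $D\in\Div(R)$ by
\[
|D|=\min\{\ord f\mid 0\ne f\in A,\ -\dv f\le D\le\dv f\}.
\]
Clearly $|-D|=|D|$ and $|D+D'|\le|D|+|D'|$.

We first show that $c_1(M)$ has a small representative when $M$ is MCM. The use of
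the Noether different below is classical, see \cite[Chapter 6]{Yo}. The ideals
$\tr(D)$ are the defect ideals that appear in the study of numerically Cartier
divisors in characteristic zero in \cite{BdFFU}.

\begin{Lemma}\label{small}
For every MCM module $M$, the class $c_1(M)$ contains an effective divisor $D$ with
$|D|\le C\rank M$.
\end{Lemma}

\begin{proof}
Clearing denominators in the separability idempotent of $K/K_A$, we obtain
$\theta=\sum a_i\otimes b_i\in R\otimes_AR$ such that
$(g\otimes1)\theta=(1\otimes g)\theta$ for all $g\in R$, and
$c=\sum a_ib_i\neq0$. The maps
\[
M\to R\otimes_AM\to M,\qquad m\mapsto\sum a_i\otimes b_im,\quad g\otimes m\mapsto gm,
\]
are $R$-linear, and their composite is multiplication by $c$. The middle module is
$R$-free, because $M$ is $A$-free. Put $r=\rank M$ and
$(\bigwedge^rM)^{**}\simeq\OO(D_0)$. Taking exterior powers and double duals, we see
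that multiplication by $c^r$ on $\OO(D_0)$ factors through a free module. This means
that $c^r\in\tr(D_0)$.

Let $v_1,\dots,v_n$ be the extensions of $\ord$ to $K$. They are nonnegative on $R$.
In a nonzero fractional ideal, the elements at which $v_i$ is not minimal form a
proper submodule. Since $k$ is infinite, a nonzero module is not a finite union of
proper submodules. So we can choose $s\in\OO(D_0)$ and $t\in\OO(-D_0)$ at which all
the $v_i$ are minimal. Then $v_i(st)\le v_i(c^r)$ for all $i$. Hence $c^r/st$ is
integral over the valuation ring of $\ord$, and
\[
\ord\Nm(st)\le r\cdot\ord\Nm(c).
\]
The divisor $D=D_0+\dv s$ satisfies $0\le D\le\dv(st)\le\dv\Nm(st)$.
\end{proof}

\begin{Lemma}\label{curve}
Let $\Gamma$ be an integral curve in the closed fiber of $\pi$. Then
$|(B\cdot\Gamma)|\le C\ord f$ whenever $0\ne f\in A$ and $B$ is a Cartier divisor on
$Y$ with $-\dv_Yf\le B\le\dv_Yf$.
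\end{Lemma}

\begin{proof}
Let $\rho:Y'\to Y$ be the normalized blow-up of $\Gamma$. Choose a prime divisor $E$
on $Y'$ with $\rho(E)=\Gamma$, and an ample divisor $H$ on $Y'$. The scheme $E$ is
projective over $k$. For a Cartier divisor $L$ on $Y'$ put
$\delta(L)=(L\cdot H^{\dim E-1}\cdot E)$. By the projection formula,
$\delta(\rho^*B)=\kappa\,(B\cdot\Gamma)$, where $\kappa>0$ is the $H$-degree of the
generic fiber of $E\to\Gamma$.

For large $n$, the reflexive sheaf $\OO_{Y'}(E+nH)$ is globally generated. So $E+nH$
is linearly equivalent to an effective Weil divisor $T'$ not containing $E$. Then
$T=E-T'$ is Cartier, since it is linearly equivalent to $-nH$. If $L$ is an effective
Cartier divisor on $Y'$, then $L-\ord_E(L)T$ is an effective Cartier divisor not
containing $E$. Therefore
\[
\delta(L)\ge\ord_E(L)\,\delta(T).
\]
Apply this to $L=\dv_{Y'}f\pm\rho^*B$, for which $0\le\ord_EL\le2\ord_Ef$. As $\delta$
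vanishes on principal divisors, we get
$\pm\kappa\,(B\cdot\Gamma)\ge-2|\delta(T)|\ord_Ef$. Now use Lemma~\ref{izumi}.
\end{proof}

Let $U\subset X$ be the regular locus. For $D\in\Div(R)$, let $\widetilde D$ be the
Weil divisor on $Y$ obtained as the closure of $\pi^*(D|_U)$. We call a Cartier divisor
on $Y$ \emph{numerically trivial} if it has degree zero on every curve in the closed
fiber.

\begin{Proposition}\label{psi}
There is a homomorphism $\Psi:\Div(R)\to\ZZ^N$, for some $N$, such that
\begin{enumerate}
\item $\|\Psi(D)\|\le C|D|$ for all $D$;
\item if $\Psi(D)=0$, then $\widetilde D$ is Cartier and numerically trivial.
\end{enumerate}
\end{Proposition}

\begin{proof}
Pull $D|_U$ back to $X_j\times_XU$ and take its closure in $X_j$. This divisor is
Cartier since $X_j$ is regular. Let $D_j$ be its pull-back to $V_j$. Then $D_j$ is
additive in $D$, and agrees with $\widetilde D$ over $U$. Let $E_1,\dots,E_s$ be the
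prime divisors of $Y$ that do not meet $\pi^{-1}(U)$. Define
\[
\Phi(D)=(\ord_{E_i}D_j)_{i,j},
\]
where $(i,j)$ runs over the pairs with $E_i\cap V_j\ne\emptyset$.

Choose $f\in A$ with $\ord f=|D|$ and $-\dv f\le D\le\dv f$. These inequalities persist
on $X_j$. Over $U$ they hold by pull-back. At the remaining prime divisors, the
closure has coefficient zero and $f$ is regular. Pulling back effective Cartier
divisors, we obtain
\begin{equation}\label{sandwich}
-\dv f\le D_j\le\dv f\qquad\text{on }V_j .
\end{equation}
Lemma~\ref{izumi} now gives $\|\Phi(D)\|\le C|D|$.

If $\Phi(D)=0$, then $\widetilde D|_{V_j}=D_j$ for all $j$, so $\widetilde D$ is Cartier.
In this case (\ref{sandwich}) and Lemma~\ref{curve} give
\begin{equation}\label{degree}
|(\widetilde D\cdot\Gamma)|\le C|D|
\end{equation}
for each fixed curve $\Gamma$. The N\'eron-Severi group of the closed fiber is finitely
generated \cite[XIII, 5.1]{SGA6}. So there are curves $\Gamma_1,\dots,\Gamma_t$ such that
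a Cartier divisor of degree zero on all of them is numerically trivial.

The image of $\Phi$ is free of finite rank. Choose a homomorphism
$\sigma:\im\Phi\to\Div(R)$ with $\Phi\sigma=\mathrm{id}$. Then $|\sigma(z)|\le C\|z\|$.
Hence $D'=D-\sigma\Phi(D)$ satisfies $\Phi(D')=0$ and $|D'|\le C|D|$. Put
\[
\Psi(D)=\bigl(\Phi(D),\,(\widetilde{D'}\cdot\Gamma_1),\dots,
(\widetilde{D'}\cdot\Gamma_t)\bigr).
\]
Statement (1) follows from (\ref{degree}) applied to $D'$. If $\Psi(D)=0$, then $D'=D$,
and (2) follows.
\end{proof}

\begin{Lemma}\label{divisible}
If $\widetilde D$ is Cartier and numerically trivial, then the class of $D$ lies in
$\Cl^\tau(R)$.
\end{Lemma}

\begin{proof}
Let $Y_{\bar k}$ be the geometric closed fiber. A numerically trivial line bundle on a
projective scheme over $\bar k$ has a positive power in $\Pic^0$
\cite[XIII, 4.6]{SGA6}. Choose $a>0$ such that $L=\OO_Y(a\widetilde D)$ restricts to an
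element of $\Pic^0(Y_{\bar k})$.

Let $n$ be invertible in $R$. The group $\Pic^0(Y_{\bar k})$ is $n$-divisible, so $L$
has Chern class zero in $H^2(Y_{\bar k},\mu_n)$. The Kummer sequence and proper base
change give
\[
\Pic(Y)/n\hookrightarrow H^2(Y,\mu_n)\simeq H^2(Y_{\bar k},\mu_n).
\]
Thus $L$ is an $n$-th power. Applying $\pi_*:\Cl(Y)\to\Cl(R)$, we see that the class of
$a(\deg\pi)D$ is divisible by $n$.
\end{proof}

We can now prove the main technical result.

\begin{Theorem}\label{main}
Let $R$ be an excellent normal local domain. Then $N^1(R)$ is a free abelian group of
finite rank. For any norm on $N^1(R)_\RR$, there is a constant $C$ such that
\[
\|c_1(M)\|\le C\rank M
\]
for every MCM module $M$.
\end{Theorem}

\begin{proof}
We may assume $d\ge2$, and by Lemma~\ref{descent} we may replace $R$ by $\check R$. By
Proposition~\ref{psi}(2) and Lemma~\ref{divisible}, the surjection $\Div(R)\to N^1(R)$
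factors through $\im\Psi\subset\ZZ^N$. So the torsion-free group $N^1(R)$ is finitely
generated. Moreover the class of any $D$ has norm at most $C|D|$, by
Proposition~\ref{psi}(1). Lemma~\ref{small} completes the proof.
\end{proof}

\begin{Remark}\label{sharp}
Put $\varrho=\rank N^1(R)$. The MCM modules of rank $r$ have $O(r^\varrho)$ first Chern
classes in $N^1(R)$. This is the exact order of growth when $R$ is Cohen-Macaulay.
Indeed, by taking syzygies we find MCM modules $M_1,\dots,M_\varrho$ with independent
classes. The modules $R^{b}\oplus\bigoplus M_i^{a_i}$ of rank $r$ then give at least
$\varepsilon r^\varrho$ classes, for a fixed $\varepsilon>0$.
\end{Remark}

\section{On rings with finitely generated class group}

\begin{Theorem}\label{conj}
Let $R$ be an excellent normal local domain such that $\Cl(R^{sh})$ is finitely
generated. Then, for every $r\ge1$, the set
\[
\{c_1(M)\in\Cl(R)\mid M\text{ is an MCM module of rank }r\}
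\]
is finite, with at most $Cr^{\rank\Cl(R)}$ elements. In particular, there are only
finitely many isomorphism classes of MCM modules of rank one.
\end{Theorem}

\begin{proof}
In a finitely generated abelian group, an element divisible by all powers of a prime is
torsion. Since $\Cl(R)\subset\Cl(R^{sh})$, the group $\Cl^\tau(R)$ is the torsion subgroup
of $\Cl(R)$, and it is finite. Now apply Theorem~\ref{main}.
\end{proof}

Under the same hypothesis, Theorem~\ref{main} shows that the closure of Takahashi's cone
\cite{Ta} in $(\ZZ\oplus\Cl(R))_\RR$ has no nonzero point of rank zero.

Proposition~\ref{psi} can also be used to verify the hypothesis. Polstra \cite{Po} showed
that the class group of a strongly $F$-regular local ring has finite torsion, and asked
whether it is finitely generated. The last step of the next proof follows his idea of
finding the divisorial ideals as summands of a single $F^e_*R$.

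\begin{Theorem}\label{Freg}
Let $R$ be an $F$-finite strongly $F$-regular local ring of characteristic $p>0$. Then
$\Cl(R)$ and $\Cl(R^{sh})$ are finitely generated. Hence the conclusions of
Theorem~\ref{conj} hold for $R$.
\end{Theorem}

\begin{proof}
The ring $R$ is excellent and normal, and $\check R$ is again $F$-finite and strongly
$F$-regular. So we may assume that we are in the setting of Section~\ref{chern}. Let
$G\subset\Cl(R)$ be the image of $\ker\Psi$. Since $\Cl(R)/G$ is finitely generated, it
suffices to show that $G$ is finite.

We claim that there is an $n$ with $\tr(D)\not\subset\m^n$ for all $D\in\ker\Psi$. Let $H_0$
be a very ample line bundle on $Y$. By Fujita's vanishing theorem over a Noetherian ring
\cite[Theorem 1.5]{Ke}, there is an $m_0$ such that $H^i(Y,H_0^m\otimes L)=0$ for $i>0$,
$m\ge m_0$ and all nef line bundles $L$. By Castelnuovo-Mumford regularity, there is a power
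$H$ of $H_0$ such that $H\otimes L$ is globally generated for all nef $L$. As $Y$ is
generically finite over the affine scheme $X$, there is a nonzero section $z$ of $H^{-1}$.
Fix a closed point $y\in Y$ and a local equation $z_y\in\OO_{Y,y}$ of $z$.

Let $D\in\ker\Psi$. Choose sections of $H(\widetilde D)$ and $H(-\widetilde D)$ that do not
vanish at $y$, and multiply them by $z$. We get $s\in\Gamma(Y,\OO_Y(\widetilde D))$ and
$t\in\Gamma(Y,\OO_Y(-\widetilde D))$ such that $st$ is a unit times $z_y^2$ in $\OO_{Y,y}$.

The ring $R'=\Gamma(Y,\OO_Y)$ is finite over $R$. Independently of $D$, choose a $K$-basis
$\{e_i\}\subset R'$ of the function field of $Y$, with dual basis $\{\lambda_i\}$, and choose
$0\ne b\in R$ with $b\lambda_i(R')\subset R$ for all $i$. If $g$ is a local equation of $D$ at
a height one prime $P$, then $gs\in R'_P$. Hence $b\lambda_i(s)\in\OO(D)$, and so
$bs\in\OO(D)R'$. In the same way $bt\in\OO(-D)R'$. Thus $\tr(D)\OO_{Y,y}$ contains the fixed
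nonzero element $b^2z_y^2$. The claim follows from Krull's intersection theorem.

Let $I_e$ be the ideal of all $a\in R$ such that the map $R\to F^e_*R$, $1\mapsto a$, does not
split. These ideals decrease, and their intersection is zero by strong $F$-regularity. By
Chevalley's lemma, $I_e\subset\m^n$ for some $e$. For $D\in\ker\Psi$, the claim applied to
$p^eD$ gives $s\in\OO(-p^eD)$ and $t\in\OO(p^eD)$ with $st\notin I_e$. So the composite
\[
R\xrightarrow{\ s\ }F^e_*\OO(-p^eD)\xrightarrow{\ t\ }F^e_*R
\]
splits, and hence so does the first map. Tensoring with $\OO(D)$ and taking double duals, we
see that $\OO(D)$ is a direct summand of $F^e_*R$. As $e$ does not depend on $D$, the
Krull-Schmidt theorem shows that $G$ is finite.
\end{proof}

\section{On rings that are regular in codimension two}

In this section we assume nothing about the class group or about resolutions of
singularities.

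\begin{Theorem}\label{R2S3}
Let $R$ be an excellent local ring satisfying $(R_2)$ and $(S_3)$, for example an excellent
isolated singularity with $\depth R\ge3$. Then, for every $r$, the MCM modules of rank $r$
have only finitely many first Chern classes in $\Cl(R)$. In particular, there are only finitely
many isomorphism classes of MCM modules of rank one.
\end{Theorem}

The proof is by compactness. Unlike Theorem~\ref{conj}, it gives no estimate for the number of
classes. We need two rigidity lemmas. Step 1 of the first is the classical argument that such
rings have a discrete divisor class group in the sense of Danilov \cite{Da}.

\begin{Lemma}\label{rigid}
Let $R$ be a complete local ring satisfying $(R_2)$ and $(S_3)$, with $k$ separably closed. Let
$R\to S$ be a regular local homomorphism with $S$ complete. Then $\Cl(R)\to\Cl(S)$ is bijective.
\end{Lemma}

\begin{proof}
In Steps 1 and 2, let $T$ be any complete local ring satisfying $(R_2)$ and $(S_3)$, and let $U$
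be its regular locus. The ideal of the singular locus has grade at least three, so
$H^0(U,\OO_U)=T$ and $H^1(U,\OO_U)=0$.

\emph{Step 1. The map $\Pic(U_{T[[t_1,\dots,t_n]]})\to\Pic(U)$ given by $t_i\mapsto0$ is
injective.}
By induction we may assume $n=1$. Put $W=U_{T[[t]]}$. Let $L\in\Pic(W)$ be in the kernel, and let
$I=\Gamma(W,L)$, a reflexive $T[[t]]$-module. There is an exact sequence
\[
0\to I\xrightarrow{t}I\to T\to H^1(W,L)\xrightarrow{t}H^1(W,L)\to0 .
\]
The complement of $W$ has grade at least three, so $H^1(W,L)\simeq\Ext^1_{T[[t]]}(I^*,T[[t]])$.
This module is finitely generated, and so it vanishes by Nakayama's lemma. Hence $I/tI\simeq T$.
Thus $I$ is cyclic and $L$ is trivial.

\emph{Step 2. Let $P$ be a smooth $T$-algebra and $L\in\Pic(U_P)$. If two sections
$\sigma,\sigma':\Spec T\to\Spec P$ meet the same connected component $Z$ of the closed fiber,
then $\sigma^*L\simeq\sigma'^*L$.}
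Let $q\in Z$ be the point on $\sigma$, and let $\eta$ be the generic point of $Z$. The completion
of $P_q$ is $T[[t_1,\dots,t_n]]$, with $\sigma$ given by $t_i\mapsto0$. By Step 1, $L$ and the
base change of $\sigma^*L$ have the same class in $\Cl(\widehat{P_q})$. So they have the same class
in $\Cl(P_q)$, and hence in $\Cl(P_\eta)$. The same holds for $\sigma'$, and
$\Cl(T)\to\Cl(P_\eta)$ is injective.

\emph{Step 3.}
Only surjectivity needs proof. Let $U$ now be the regular locus of $R$. By Popescu's theorem, any
element of $\Cl(S)$ is $\tau^*L$ for a smooth $R$-algebra $P$, an $R$-morphism
$\tau:\Spec S\to\Spec P$ and some $L\in\Pic(U_P)$. Let $Z$ be the connected component of the closed
fiber of $P$ containing the image of the closed point. Since $k$ is separably closed, $Z$ has a
$k$-point. So $Z$ is geometrically connected, and there is a section $\sigma:\Spec R\to\Spec P$
meeting $Z$. Apply Step 2 to the smooth $S$-algebra $P\otimes_RS$ and the sections induced by $\tau$
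and $\sigma$. It shows that $\tau^*L$ is the image of $\sigma^*L\in\Cl(R)$.
\end{proof}

\begin{Lemma}\label{factor}
Let $R$ be a complete local ring and $x_1,x_2,x_3\in\m$ a regular sequence. There is an integer $N$
with the following property. If a $3\times3$ matrix $Q$ over $R$ has all $2\times2$ minors zero and
$Q\equiv(x_ax_b)\bmod\m^N$, then $Q=(u_av_b)$ for some $u,v\in R^3$.
\end{Lemma}

\begin{proof}
Put $F=R^3$ and $x=(x_1,x_2,x_3)\in F$, and regard matrices as elements of $F\otimes F$. Consider
the complex
\[
0\to R\xrightarrow{(x,-x)}F\oplus F\xrightarrow{\ \alpha\ }F\otimes F
\xrightarrow{\ \beta\ }\textstyle\bigwedge^2F\otimes\bigwedge^2F,
\]
where $\alpha(y,z)=y\otimes x+x\otimes z$ and $\beta(y\otimes z)=(x\wedge y)\otimes(x\wedge z)$.
It is exact on $W=\Spec R\setminus V(x_1,x_2,x_3)$, because $x$ is locally part of a basis there.
Since $H^0(W,\OO_W)=R$ and $H^1(W,\OO_W)=0$, we have $\ker\beta=\im\alpha$ over $R$.

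Say that an element of a free module has \emph{order} $\ge n$ if its coordinates lie in $\m^n$. By
the Artin-Rees lemma there is an $h\ge0$ such that, for both $\alpha$ and $\beta$, an element of the
image of order $\ge n+h$ has a preimage of order $\ge n$. Put $N=2h+1$. Suppose that
\[
Q=u\otimes v+\epsilon,
\]
where $u-x$ and $v-x$ have order $\ge h+1$, and $\epsilon$ has order $\ge n\ge N$. By assumption
this holds with $u=v=x$ and $n=N$.

The part of $\bigwedge^2Q$ that is linear in $\epsilon$ is the image of $\epsilon$ under
$y\otimes z\mapsto(u\wedge y)\otimes(v\wedge z)$. It has order $\ge2n$, since $\bigwedge^2Q=0$. Hence
$\beta(\epsilon)$ has order $\ge n+h+1$. So $\beta(\epsilon)=\beta(\epsilon')$ with $\epsilon'$ of
order $\ge n+1$. Then $\epsilon-\epsilon'=\alpha(y,z)$ with $y,z$ of order $\ge n-h\ge h+1$. Now
\[
Q-(u+y)\otimes(v+z)=\epsilon'+y\otimes(x-v)+(x-u)\otimes z-y\otimes z
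\]
has order $\ge n+1$. Repeating this step and passing to the limit proves the lemma.
\end{proof}

We shall record divisor classes by matrices. Over a normal domain, say that a matrix
\emph{represents} the class of $D$ if it has the form $(s_at_b)$ with $s_a\in\OO(D)$ and
$t_b\in\OO(-D)$, and no height one prime contains all its entries. We make three observations.

\begin{enumerate}
\item[(i)] A matrix represents at most one class. Indeed, it determines the vector $(s_a)$ up to a
scalar, and the $s_a$ generate $\OO(D)$ at every height one prime.
\item[(ii)] The Kronecker product of representing matrices represents the sum of the classes.
\item[(iii)] Let $M$ be a torsion-free module of rank $r$ with a presentation matrix
$\varphi:R^m\to R^n$. Then $\bigwedge^{n-r}\varphi$ represents $c_1(M)$, and its entries define the
non-free locus of $M$. To see this, note that each $\xi\in\bigwedge^{n-r}R^m$ gives a functional
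$\omega\mapsto\omega\wedge(\bigwedge^{n-r}\varphi)(\xi)$ on $\bigwedge^rR^n$. It factors through
$\bigwedge^rM$, because $\varphi$ has rank $n-r$. Up to the signs of the rows,
$\bigwedge^{n-r}\varphi$ is the matrix of this pairing between the $\omega$ and the $\xi$. Its
entries generate the $r$-th Fitting ideal of $M$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{R2S3}]
We may replace $R$ by $\check R$, and we may assume that $R$ is not regular. Let $J\subset\m$ be the
ideal of the singular locus. It has grade at least three. Choose $A\subset R$ as in
Theorem~\ref{gabber}(1). Suppose that $M_1,M_2,\dots$ are MCM modules of rank $r$ with pairwise
distinct first Chern classes.

Fix a non-principal ultrafilter on $\mathbb N$, to which ``almost all'' will refer. Let $R^\natural$ be
the quotient of $R^{\mathbb N}$ by the ideal of sequences $(a_i)$ such that, for each $N$, we have
$a_i\in\m^N$ for almost all $i$. Write $\lim a_i$ for the class of a sequence. This ring is the
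catapower of $R$ \cite[Chapter 8]{Sc}. It is a complete Noetherian local ring, flat over $R$, with
maximal ideal $\m R^\natural$. Its residue field is an ultrapower of $k$, and so is separable over $k$.
Thus $R\to R^\natural$ is a formally smooth map of complete local rings, and hence is regular
\cite{An}. In particular $R^\natural$ is a normal domain with singular locus $V(JR^\natural)$. Define
$A^\natural$ in the same way. It is regular of dimension $d$, and $R^\natural=R\otimes_AA^\natural$
since $R$ is finite over $A$.

We next construct a limit of the $M_i$. Identify each $M_i$ with $A^n$, where $n=r\rank_AR$. Its module
structure is given by an $A$-algebra map $\psi_i:R\to\operatorname{Mat}_n(A)$. If $g_1,\dots,g_s$ generate
$R$ over $A$, then $M_i$ has the presentation matrix
\[
\varphi_i=\bigl(g_1I_n-\psi_i(g_1)\ \big|\ \cdots\ \big|\ g_sI_n-\psi_i(g_s)\bigr).
\]
The map $\lim\psi_i$ makes $M=(A^\natural)^n$ an MCM $R^\natural$-module of rank $r$, with presentation
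matrix $\varphi=\lim\varphi_i$. Being MCM, $M$ is locally free outside $V(JR^\natural)$.

By Lemma~\ref{rigid}, $c_1(M)$ is the image of a class $\gamma\in\Cl(R)$. By (iii), applied to a
reflexive module of rank one, there is a matrix $B$ over $R$ that represents $-\gamma$ and whose entries
have no common zero outside $V(J)$. Put
\[
B_i=(\textstyle\bigwedge^{n-r}\varphi_i)\otimes B .
\]
Then $B_i$ represents $c_1(M_i)-\gamma$, while $\lim B_i$ represents $0\in\Cl(R^\natural)$. So
$\lim B_i=uv^{T}$ for column vectors $u,v$ over $R^\natural$. The entries of $\lim B_i$ generate an ideal
containing some power $J^m$. Hence so do the entries of $u$, and so do those of $v$.

Choose an $R$-regular sequence $x_1,x_2,x_3\in J^m$, and regard it as a column vector $x$. There are
matrices $G,G'$ over $R^\natural$ with $Gu=G'v=x$. Write $G=\lim G_i$ and $G'=\lim G_i'$, and put
\[
Q_i=G_iB_i(G_i')^{T}.
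\]
Then $\lim Q_i=(x_ax_b)$. That is, for each $N$ we have $Q_i\equiv(x_ax_b)\bmod\m^N$ for almost all $i$.

Extend $x_1,x_2,x_3$ to a system of parameters $x_1,\dots,x_d$. By Nakayama's lemma, for almost all $i$
the diagonal entries of $Q_i$ together with $x_4,\dots,x_d$ generate the ideal
$(x_1^2,x_2^2,x_3^2,x_4,\dots,x_d)$. For these $i$, no height one prime contains all entries of $Q_i$. So
$Q_i$ represents $c_1(M_i)-\gamma$. By Lemma~\ref{factor}, $Q_i$ also represents $0$ for almost all $i$.
By (i), $c_1(M_i)=\gamma$ for infinitely many $i$, which is a contradiction.
\end{proof}

\section{Some explicit examples}

Each example below has infinitely many MCM modules of rank one. They show that Conjectures 4.3, 4.4 and
4.5 of \cite{DK}, respectively, need an additional hypothesis. In the first two, $R$ is normal of
dimension two, so every divisor class is MCM.

\begin{Example}\label{ex1}
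Let $E=V(f_3)\subset\mathbb P^2_\CC$ be a smooth cubic. Choose $p_1,p_2\in E$ with $p_1-p_2$ of infinite
order in $\Pic(E)$. Choose a quartic form $f_4$ that vanishes at $p_1$ and $p_2$ and is not divisible by
$f_3$. Put
\[
R=\CC[x,y,z]_{(x,y,z)}/(f_3+f_4).
\]
The blow-up of the maximal ideal is regular, with exceptional curve $E$. So $R$ is an isolated
hypersurface singularity, and is normal. The surface $f_3+f_4=0$ is rational, by projection from the
origin. Therefore its class group is finitely generated, and so is the quotient $\Cl(R)$.

The surface contains the lines $L_1,L_2$ through the origin in the directions $p_1,p_2$. Restriction to
the exceptional curve gives a homomorphism $\Cl(R)\to\Pic(E)/\ZZ[\OO_E(1)]$, which sends $L_1-L_2$ to
$p_1-p_2$. So $\Cl(R)$ is infinite. Compare \cite[Example 4.2]{DK}, where the ground field is $\QQ$.
\end{Example}

\begin{Example}\label{ex2}
We use Nagata's analytically reducible normal local ring \cite[Appendix, Example 7]{Na}. For
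$w\in x\CC[[x]]$ transcendental over $\CC(x)$, Nagata constructs a regular local ring $B$ with completion
$\CC[[x,y]]$ that contains $x$, $y$ and $z=(y+w)^2$, such that $R=B[Z]/(Z^2-z)$ is normal. The rings $R$
and $R^{sh}$ both have completion $T\simeq\CC[[x,u,v]]/(uv)$.

The punctured spectrum $W$ of $T$ is the union of two punctured regular surfaces meeting in
$\Spec\CC((x))$. The Mayer-Vietoris sequence for units gives
\[
\Pic(W)=\CC((x))^\times/\CC[[x]]^\times\simeq\ZZ .
\]
The map $\Cl(R^{sh})\to\Pic(W)$ is injective, because the completion of a reflexive module has depth two
and so equals its module of sections over $W$.

Since $z\equiv y^2\bmod xB$, the ideal $P=(x,Z-y)$ satisfies $R/P\simeq B/xB$. So $P$ is a height one
prime with regular quotient. It is not principal, since $R$ is not regular. Hence $\Cl(R)$ and
$\Cl(R^{sh})$ are both infinite cyclic. Note that $R$ is a homomorphic image of a regular local ring, as
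is assumed in \cite{DK}.
\end{Example}

\begin{Example}\label{ex3}
The following modules are well known. Let $V$ be a complex abelian variety of dimension $g\ge2$, with a
projectively normal embedding given by $H$. Let $R$ be the local ring at the vertex of the cone. It is an
excellent normal isolated singularity of dimension $g+1$ and depth two.

For every nontrivial $L\in\Pic^0(V)$, we have $H^i(V,L\otimes H^n)=0$ for $0<i<g$ and all $n\in\ZZ$. So
$\bigoplus_nH^0(V,L\otimes H^n)$ localizes to an MCM module of rank one. These modules have pairwise
distinct classes in $\Cl(R)=\Pic(V)/\ZZ H$.
\end{Example}

\end{document}
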